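\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fQ}{\mathfrak Q}\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\len}{length}\DeclareMathOperator{\dlog}{dlog}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
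\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Dihedral representations in Mordell--Weil groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every odd dihedral Artin representation of $\BQ$ occurs with multiplicity one in the Mordell--Weil groups of infinitely many elliptic curves over $\BQ$. This answers a question of Rohrlich for all odd self-dual irreducible representations of dimension two. For an imaginary quadratic field of discriminant not divisible by $8$, we also construct elliptic curves over $\BQ$ which, over the Hilbert class field, have rank equal to the class number and finite Tate--Shafarevich group.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

Let $L/\BQ$ be a finite Galois extension and $\rho$ an irreducible complex representation of $\Gal(L/\BQ)$. Rohrlich \cite{Ro1} asked whether there is an elliptic curve $E/\BQ$ such that $\rho$ occurs in $E(L)\otimes\BC$. He showed that there is one when $\rho$ occurs in the permutation representation of a field of degree at most $9$. Liu and Lorenzini \cite{LL} study the related question of which fields are generated by a point on an elliptic curve. In both questions the field is prescribed; for the version in which it may be chosen, see \cite{IL}. There are self-dual $\rho$ for which root numbers predict no point on any curve \cite{Ro2}.

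We consider the case where the image of $\rho$ is dihedral of order $2n\geq 6$ and $\rho$ is odd. These are exactly the odd self-dual irreducible representations of dimension two. Such a $\rho$ is induced from a ring class character $\chi$ of order $n$ of an imaginary quadratic field $K$. Rohrlich's construction covers $n\leq 9$, and the quadratic twists of those cases. Heegner points exist for every $n$, and the problem is to show that the $\chi$-component is nonzero on some curve. The results of Cornut and Vatsal \cite{CV} fix the curve and vary the character. The method of averaging over quadratic twists \cite{BFH} treats $L$-functions of degree two, while $L(E,\rho,s)$ has degree four.

\begin{thm}\label{th:one}
Let $\rho=\mathrm{Ind}_K^\BQ\chi$ be an odd dihedral representation and $L$ the field that it cuts out. There are infinitely many elliptic curves $E/\BQ$, pairwise non-isogenous over $\overline\BQ$, such that
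\begin{enumerate}
\item $\rho$ occurs exactly once in $E(L)\otimes\BC$, and $\ord_{s=1}L(E,\rho,s)=1$;
\item the $\chi$-part of $\Sha(E/L)\otimes\BZ[\chi]$ is finite.
\end{enumerate}
\end{thm}

There is no restriction on $K$, on $n$, or on the ramification of $\rho$.

\begin{cor}\label{cor}
Let $L/\BQ$ be dihedral of degree $2n\geq6$ and cyclic over an imaginary quadratic field. Then each of the fields $L$ and $L\cap\BR$ is generated by a point of infinite order on infinitely many elliptic curves over $\BQ$.
\end{cor}

The method can also treat all characters of a class group at once.

\begin{thm}\label{th:two}
Let $K$ be an imaginary quadratic field with discriminant not divisible by $8$, class number $h_K$ and Hilbert class field $H_1$. There are infinitely many elliptic curves $E/\BQ$, pairwise non-isogenous over $\overline\BQ$, such that
\begin{enumerate}
\item $E(H_1)\otimes\BC$ is the regular representation of $\Gal(H_1/K)$, and
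$$\ord_{s=1}L(E/H_1,s)=h_K=\rank E(H_1);$$
\item $\Sha(E/H_1)$ is finite.
\end{enumerate}
\end{thm}

Our curves are quadratic twists of curves with a rational point of order $3$. The idea of showing that a Heegner point is nonzero by comparing it with an elliptic unit at an Eisenstein prime is due to Mazur \cite{Ma2} and Gross \cite{Gr1}; see also Kriz and Li \cite{KL}. That comparison needs a class number to be prime to $3$. Here the class number is that of a ring class field, and we have no control over it.

We avoid this hypothesis by giving the curve additive reduction of type IV at a set of primes inert in $K$. Its Heegner points then come from a modular curve with non-split Cartan level at these primes, as in Kohen--Pacetti \cite{KP} and Cai--Chen--Liu \cite{CCL}. The main new step is that a $3$-descent takes such a point to the \emph{Kolyvagin derivative} of an elliptic unit at these primes (Proposition \ref{descent} and \eqref{value}). The argument of Kolyvagin and Rubin \cite{Ko,Ru}, run with inert primes, makes this derivative indivisible by $3$ whatever the class group is. Finally, Kane's theorem on linear equations in primes \cite{Ka} supplies curves with the required reduction. Related links between changes of level and Kolyvagin derivatives appear in the work of W.~Zhang \cite{Zh} and, for quadratic twists, of Sun \cite{Su}. The method says nothing about even dihedral representations.

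\section{\bf Elliptic Units and Heegner Points}

\subsection{The Characters}

Let $K$ be an imaginary quadratic field of discriminant $D$. Write $\CO_n$ for its order of conductor $n$ and $H_n$ for the ring class field. We regard $\overline\BQ$ as a subfield of $\BC$, with complex conjugation $\tau$, and fix an embedding $\overline\BQ\subset\overline\BQ_3$. Let $\omega$ be the quadratic character of $\BQ(\mu_3)$, and for an odd prime $\ell$ let $\varphi_\ell$ be the quadratic character of conductor $\ell$. We use the same symbols for their restrictions to $G_K$.

A ring class character is uniquely a product $\chi=\xi\psi$, where $\xi$ has order prime to $3$ and $\psi$ has order a power of $3$. Throughout this section, $\CX$ is a nonempty set of ring class characters, all of the same conductor $c$, which is stable under Galois conjugation of the values. Let $\Xi$ be the set of their prime-to-$3$ parts $\xi$. We assume the following condition $(*)$:
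\begin{enumerate}
\item[(i)] there is a prime $\ell\nmid 6D$ such that $\xi\varphi_\ell$ is unramified at $\ell$ for every $\xi\in\Xi$;
\item[(ii)] for each $\xi\in\Xi$, of conductor $c(\xi)$, the quotient $c/c(\xi)$ is a power of $3$; if it is not $1$, then either $3\mid c(\xi)$, or $3\CO_1=\fp^2$ and $\xi(\fp)=-1$.
\end{enumerate}
By (i), $\ell$ divides $c(\xi)$, so $\CO_{c(\xi)}^\times=\{\pm1\}$. Moreover an inertia group above $\ell$ in $G_K$ contains an element $g_\ell$ with
$$\xi(g_\ell)=-1\quad\text{for all }\xi\in\Xi.$$
In particular $\xi\neq1,\omega$.

Put $H=H_c$, and let $F/K$ be its maximal subextension of degree prime to $3$. Let $R$ be a finite unramified extension of $\BZ_3$ containing the values of all characters of $\Gal(F/K)$, and put $k=R/3R$. If $L/K$ is finite abelian and contains $F$, let $\Delta_L$ be the prime-to-$3$ part of $\Gal(L/K)$. For a $\Gal(L/K)$-module $X$ put
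$$X^\xi=e_\xi(X\otimes R),\qquad e_\xi=\frac1{\#\Delta_L}\sum_{g\in\Delta_L}\xi(g)^{-1}g.$$
These modules are written additively. Since $\xi\ne\omega$, the module $(L^\times)^\xi$ is torsion free. Hence $(L'^\times)^\xi$ is saturated in $(L^\times)^\xi$ whenever $F\subset L'\subset L$.

\begin{defn}
A prime $p\nmid6cD$ is \emph{suitable} if it splits in $K$, say $p=\fp\bar\fp$, and $\xi(\fp)\neq\omega(p)$ for all $\xi\in\Xi$.
\end{defn}

This does not depend on the choice of $\fp$, because $\xi(\bar\fp)=\xi(\fp)^{-1}$. We fix a suitable prime $p_0=\fp_0\bar\fp_0$ with $p_0\equiv1\pmod 3$. One exists by Chebotarev's theorem, applied to $g_\ell$ in $F(\mu_3)/K$.

\subsection{The Euler System}

Put $\bq=e^{2\pi iz}$ and
$$U(z)=\left(\frac{\eta(z)\,\eta(p_0^2z)}{\eta(p_0z)^2}\right)^{8}\in\bq^{(p_0-1)^2/3}\big(1+\bq\BZ[[\bq]]\big).$$
Since $24\mid 8(p_0-1)^2$, this is a function on $X_0(p_0^2)$ over $\BQ$. It is a unit away from the cusps over $\BZ[1/p_0]$, and it is invariant under the Fricke involution. The product expansion gives, for every prime $q\nmid 2p_0$,
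\begin{equation}\label{hecke}
U(qz)\prod_{i=0}^{q-1}U\Big(\frac{z+i}q\Big)=U(z)^{q+1}.
\end{equation}
Let $V_d$ be the substitution $z\mapsto dz$ and $G=\sum_{n\ge1}\sigma_1(n)\bq^n$. Then
\begin{equation}\label{dlogU}
\dlog U=\Big(\frac{(p_0-1)^2}3-8(1-p_0V_{p_0})^2G\Big)\frac{d\bq}\bq\equiv(1-V_{p_0})^2G\,\frac{d\bq}\bq\pmod3 .
\end{equation}

Let $M\geq9$ be a power of $3$. A \emph{Kolyvagin prime} is a prime $q\nmid 6cD$, inert in $K$, with $q\equiv-1\pmod M$. Let $n$ be a squarefree product of such primes. Then $\Gal(H_{cn}/H)=\prod_{q\mid n}G_q$, where $G_q=\langle\sigma_q\rangle$ is the inertia group at $q$ and has order $q+1$. The prime $q\CO_1$ splits completely in $H_{cn/q}$. Define
$$\varepsilon_n=U\big(\BC/\CO_{cn},\ \fp_0^{-2}\CO_{cn}/\CO_{cn}\big)\in H_{cn}^\times.$$
Recall that the Artin symbol $\Fr_\fa$ acts on such a point by multiplying the lattice by $\fa^{-1}$.

\begin{lem}\label{relations}
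\begin{enumerate}
\item The divisor of $e_\xi\varepsilon_n$ is zero.
\item The norm of $\varepsilon_{nq}$ to $H_{cn}$ is $\varepsilon_n^{q+1}$, and $\varepsilon_{nq}\equiv\varepsilon_n^q$ modulo every prime above $q$.
\item $\tau\varepsilon_n=\Fr_{\fp_0}^{-2}\varepsilon_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $\varepsilon_n$ is a unit outside $p_0$. The divisors above $p_0$ have no $\xi$-part, since $\xi(\fp_0)\neq1$. This gives (1). The $G_q$-conjugates of the point of conductor $cnq$ form the image under $T_q$ of the point of conductor $cn$, and each reduces to the Frobenius twist of that point \cite[proof of Proposition 3.7]{Gr2}. Together with \eqref{hecke} this gives (2). Finally, the Fricke involution sends $(\BC/\fp_0^2\CO_{cn},\CO_{cn}/\fp_0^2\CO_{cn})$ to $(\BC/\CO_{cn},\bar\fp_0^{-2}\CO_{cn}/\CO_{cn})$, which gives (3).
\end{proof}

Put $D_q=\sum_{i=0}^q i\sigma_q^i$ and $D_n=\prod_{q\mid n}D_q$. Fix a set $S\subset G_F$ of representatives for $\Gal(H/F)$, and put
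$$z_n^\xi=\sum_{g\in S}gD_ne_\xi\varepsilon_n\in(H_{cn}^\times)^\xi.$$
The norm relation gives
\begin{equation}\label{telescope}
(\sigma_q-1)D_{nq}e_\xi\varepsilon_{nq}=(q+1)D_ne_\xi(\varepsilon_{nq}-\varepsilon_n).
\end{equation}
So $\sigma\mapsto M^{-1}(\sigma-1)D_ne_\xi\varepsilon_n$ is a cocycle on $\Gal(H_{cn}/H)$ with values in the torsion free module $(H_{cn}^\times)^\xi$. By Hilbert's Theorem 90, $D_ne_\xi\varepsilon_n$ is congruent modulo $M(H_{cn}^\times)^\xi$ to an element of $(H^\times)^\xi$. Let $\kappa_n^\xi$ be the norm of this element to $F$. Then
$$\kappa_n^\xi=z_n^\xi-M\beta_n\in(F^\times)^\xi\qquad\text{for some }\beta_n\in(H_{cn}^\times)^\xi.$$
By saturation, $\kappa_n^\xi$ is well defined modulo $M(F^\times)^\xi$. We take $\kappa_1^\xi=z_1^\xi$.

Let $q\nmid n$ be a Kolyvagin prime, $\fQ$ a prime of $\overline\BQ$ above it, and $v_\fQ$ the valuation with $v_\fQ(q)=1$. If $\varpi$ is a uniformizer of $H_{cnq}$ at $\fQ$, then the residue $\theta\in\BF_{q^2}^\times$ of $\sigma_q(\varpi)/\varpi$ has order $q+1$. Put $\zeta=\theta^{(q+1)/M}$. For $x\in H_{cn}^\times$, define $l_\fQ(x)\in\BZ/M$ by
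$$\big(xq^{-v_\fQ(x)}\big)^{(q^2-1)/M}\equiv\zeta^{l_\fQ(x)}\pmod\fQ.$$
We extend $v_\fQ$ and $l_\fQ$ by $R$-linearity.

\begin{lem}\label{derived}
\begin{enumerate}
\item Away from $n$, the divisor of $\kappa_n^\xi$ is divisible by $M$.
\item $v_\fQ(\kappa_{nq}^\xi)\equiv-l_\fQ(\kappa_n^\xi)\pmod M$.
\item If $\xi^2=1$ and $n$ has $r$ prime factors, then $\tau\kappa_n^\xi\equiv(-1)^r\kappa_n^\xi\pmod M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma \ref{relations}(1), since $H_{cn}/H$ is unramified away from $n$.

For (2), we have $v_\fQ(z^\xi_{nq})=0$, so the $\varpi$-adic valuation of $\beta_{nq}$ is $-\frac{q+1}Mv_\fQ(\kappa^\xi_{nq})$. Hence the residue of $(\sigma_q-1)\beta_{nq}$ in $\BF_{q^2}^\times\otimes R$ is $-v_\fQ(\kappa^\xi_{nq})\cdot\zeta$. On the other hand, \eqref{telescope} gives
$$(\sigma_q-1)\beta_{nq}=\frac{q+1}M\sum_{g\in S}gD_ne_\xi(\varepsilon_{nq}-\varepsilon_n).$$
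By Lemma \ref{relations}(2), this has the same residue as $\frac{q^2-1}Mz_n^\xi$, namely $l_\fQ(z_n^\xi)\cdot\zeta=l_\fQ(\kappa_n^\xi)\cdot\zeta$.

In (3), $\tau$ commutes with $e_\xi$, and $\tau D_q\tau\equiv-D_q\pmod M$. Now use Lemma \ref{relations}(3) and $\xi(\fp_0)^2=1$.
\end{proof}

\subsection{Indivisibility of the Derived Units}

Write $\Cl^\xi=\Cl(F)^\xi$. Let $i(\xi,n)$ be the largest $i$ such that $\kappa_n^\xi\in3^i(F^\times)^\xi$.

\begin{lem}\label{index}
Each $i(\xi,1)$ is finite, and $\sum_{\xi\in\Xi}i(\xi,1)=\sum_{\xi\in\Xi}\len_R\Cl^\xi$.
\end{lem}

\begin{proof}
For a lattice $\fa$ homothetic to $\BZ+\BZ z$ with $\mathrm{Im}(z)>0$, put $\Phi(\fa)=\log\big(\mathrm{Im}(z)^{1/4}|\eta(z)|\big)$. For a multiple $d$ of $c(\xi)$ put $S_d=\sum_{\fa\in\Pic\CO_d}\xi(\fa)\Phi(\fa)$. Kronecker's limit formula for primitive ring class characters \cite{Me} reads $L'(0,\xi)=-2S_{c(\xi)}$. This is nonzero since $\xi\ne1$.

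The sum of $\Phi$ over the four sublattices of index $3$ in $\fa$ is $4\Phi(\fa)$ plus a constant. We sort these sublattices by their orders. If $d=c(\xi)$ is divisible by $3$, we get $4S_d=S_{3d}$, because $\xi$ does not factor through $\Pic\CO_{d/3}$. If $d=c(\xi)$ is prime to $3$ and $3\CO_1=\fp^2$, we get $4S_d=S_{3d}+\xi(\fp)S_d$. In both cases $4S_d=S_{3d}+3S_{d/3}$ for $d=3^jc(\xi)$ with $j\geq1$. So (ii) shows that $S_c=\nu S_{c(\xi)}$ for an integer $\nu$ prime to $3$. Therefore
\begin{equation}\label{limit}
\sum_{g\in\Gal(H/K)}\xi(g)^{-1}\log|g\varepsilon_1|=8(1-\xi(\fp_0))^2S_c=-4\nu(1-\xi(\fp_0))^2L'(0,\xi).
\end{equation}

It is enough to prove the lemma for one Galois orbit in $\Xi$. Such an orbit is the set of faithful characters of a cyclic group $C=\Gal(F'/K)$, with $F'\subset F$. For $1<d\mid\#C$, let $e_d\in\BZ_{(3)}[C]$ be the idempotent of the characters of order $d$. Let $h_d$ and $w_d$ be the orders of the $e_d$-parts of $\Cl(F')\otimes\BZ_{(3)}$ and $\mu(F')\otimes\BZ_{(3)}$. Let $R_d$ be the covolume of the logarithmic image of $e_d(\CO_{F'}^\times\otimes\BZ_{(3)})$ in $e_d\BR[C]$, relative to $e_d\BZ_{(3)}[C]$. Write $\sim$ for equality up to $\BZ_{(3)}^\times$. Since $3\nmid\#C$, the class number formulas for the fields between $K$ and $F'$ give, by M\"obius inversion,
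$$\prod_{\xi'\text{ of order }d}L'(0,\xi')\sim h_dR_d/w_d.$$

Take $d=\#C$. Then $w_d=1$, because $\omega\notin\Xi$. The covolume of $\BZ_{(3)}[C]e_dN_{H/F'}\varepsilon_1$ is, up to $\sim$, the product of \eqref{limit} over the orbit. The product of the numbers $1-\xi(\fp_0)$ is an integer prime to $3$, so this covolume is $\sim h_dR_d$. Hence the submodule has index $h_d$ in the $e_d$-part of the units. Now tensor with $R$. Each $(\CO_F^\times)^\xi$ is free of rank one and saturated in $(F^\times)^\xi$, and the lemma follows.
\end{proof}

\begin{prop}\label{primitive}
There is a squarefree integer $m$ prime to $6cD$, whose prime factors are inert in $K$ and congruent to $2$ modulo $3$, such that
$$z_m^\xi\notin3(H_{cm}^\times)^\xi\qquad\text{for every }\xi\in\Xi.$$
\end{prop}

\begin{proof}
Choose $M>3^{i(\xi,1)}\#\Cl^\xi$ for all $\xi$. Let $C_n^\xi\subset\Cl^\xi$ be the $\xi$-part of the subgroup generated by the primes above $n$. Starting from $n=1$, we add one prime at a time and keep the inequalities
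\begin{equation}\label{induct}
\len C_n^\xi\leq i(\xi,1)-i(\xi,n)\qquad(\xi\in\Xi).
\end{equation}
Put $w_\xi=3^{-i(\xi,n)}\kappa_n^\xi$. Suppose that $q\nmid n$ is a Kolyvagin prime such that
\begin{equation}\label{detect}
l_\fQ(w_\xi)\not\equiv0\pmod 3\qquad\text{for all }\xi\in\Xi.
\end{equation}
By Lemma \ref{derived}(2), $v_\fQ(\kappa_{nq}^\xi)$ is a unit times $3^{i(\xi,n)}$, so $i(\xi,nq)\leq i(\xi,n)$. The $\xi$-part of the divisors of $F$ above $q$ is generated by $\fq=e_\xi(\fQ\cap F)$. By Lemma \ref{derived}(1) and the choice of $M$, the divisor of $3^{-i(\xi,nq)}\kappa_{nq}^\xi$ gives
$$3^{i(\xi,n)-i(\xi,nq)}[\fq]\in C_n^\xi.$$
Thus \eqref{induct} holds for $nq$.

Now suppose that $C_n^{\xi_0}\neq\Cl^{\xi_0}$ for some $\xi_0$. Choose a nonzero $R$-linear map $\alpha_0:\Cl^{\xi_0}/C_n^{\xi_0}\to k$. If $\xi_0^2=1$, take it to be an eigenvector of $\tau$. Let $r$ be the number of prime factors of $n$. Call $\alpha_0$ \emph{exceptional} if $\xi_0^2=1$ and $\alpha_0\circ\tau=(-1)^r\alpha_0$. We claim that there is a $q$ satisfying \eqref{detect}, and also $\alpha_0([\fq])\neq0$ unless $\alpha_0$ is exceptional.

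Put $L=F(\mu_M)$. The group $G_K$ acts through $\omega$ on the kernel $H^1(L/F,\mu_3)$ of $F^\times/3\to L^\times/3$. Since $\xi\ne\omega$, Kummer theory attaches to $w_\xi$ a nonzero homomorphism $\alpha_\xi:G_L\to\mu_3\otimes k$. It transforms by $\omega\xi^{-1}$ under conjugation by $G_K$. By class field theory, $\alpha_0$ gives a homomorphism $G_F\to k$ that transforms by $\xi_0$. Its restriction to $G_L$ is nonzero, because $L/K$ is abelian and $\xi_0\neq1$. All these maps factor through $\Omega=\Gal(L'/L)$, for a finite abelian extension $L'/L$ of exponent $3$ which is Galois over $\BQ$.

The element $\tau g_\ell^{r+1}$ is an involution on $L$, so its cube $\tau'$ is an involution on $L'$. For each of our maps $\alpha$, put
$$\alpha^+(\gamma)=\alpha\big((\tau'\gamma)^2\big)=\alpha(\tau'\gamma\tau')+\alpha(\gamma)\qquad(\gamma\in\Omega).$$
If the character $\xi$ belonging to $\alpha$ has $\xi^2\neq1$, the two terms transform by different characters, so $\alpha^+\neq0$. If $\xi^2=1$, then $\tau'w_\xi\equiv-w_\xi\pmod 3$ by Lemma \ref{derived}(3). As $\tau'$ also inverts $\mu_3$, we get $\alpha_\xi^+=2\alpha_\xi\neq0$. In the same way $\alpha_0^+=2\alpha_0$ if $\xi_0^2=1$ and $\alpha_0$ is not exceptional.

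Decompose $\Omega$ under $\Delta_L$, with one summand for each class $\{\vartheta^{\pm3^j}:j\geq0\}$ of characters. Each $\alpha^+$ factors through one summand. The Frobenius of $R$ carries $w_\xi$ to $w_{\xi^3}$ modulo $3$, so $\alpha_\xi^+$ and $\alpha_{\xi^3}^+$ have the same kernel. Hence each summand carries at most three kernels to be avoided: two from the $\alpha_\xi^+$ and one from $\alpha_0^+$. An $\BF_3$-vector space is not a union of three proper subspaces. So some $\gamma\in\Omega$ lies in none of the kernels of the nonzero $\alpha^+$.

Choose a large prime $q$ and a prime $\fQ$ above it with Frobenius $\tau'\gamma$ in $L'/\BQ$. Then $q$ is a Kolyvagin prime, and the Frobenius of $\fQ$ over $K$ is $(\tau'\gamma)^2\in\Omega$. Thus $\alpha_\xi^+(\gamma)\ne0$ gives \eqref{detect}, and $\alpha_0^+(\gamma)=\alpha_0([\fq])$. This proves the claim.

If $\alpha_0$ is not exceptional, then $C_{nq}^{\xi_0}$ is larger than $C_n^{\xi_0}$. If it is exceptional and $C_{nq}^{\xi_0}=C_n^{\xi_0}$, then the same $\alpha_0$ is not exceptional at the next step. After finitely many steps we reach $m$ with $C_m^\xi=\Cl^\xi$ for all $\xi$. Sum \eqref{induct} over $\Xi$ and apply Lemma \ref{index}. We get $i(\xi,m)=0$ for all $\xi$, and the proposition follows by saturation.
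\end{proof}

\subsection{The Modular Curve}\label{curve}

Fix $m$ as in Proposition \ref{primitive}. Let $E/\BQ$ be an elliptic curve without complex multiplication that satisfies the following condition $(**)$:
\begin{enumerate}
\item[(a)] $E$ has a rational point of order $3$, and its conductor is $N=m^2p_0^2N'$ with $(N',mp_0)=1$;
\item[(b)] at each $q\mid m$, inertia acts on the Tate module $T_3E$ through a group of order $3$;
\item[(c)] each $p\mid N'$ is suitable, and either $p\,\|\,N'$ and $a_p(E)=\omega(p)$, or $p^2\,\|\,N'$ and $p\equiv1\pmod3$.
\end{enumerate}
Such curves are constructed in Section 3. Note that $(N,6cD)=1$ and that $a_p(E)\equiv1+p\pmod3$ for all $p\nmid N$. In particular $E$ has good ordinary reduction at $3$.

Put $N_0=p_0^2N'$. Letting the operators $V_d$ act on modular units in additive notation, define a unit on $X_0(N_0)$ by
$$U_E=\prod_{p\mid N'}\big(1-\omega(p)V_p\big)^{\ord_pN'}\,U.$$
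It also satisfies \eqref{hecke}, for $q\nmid 2N_0$. Let $f=\sum a_n(E)\bq^n\,d\bq/\bq$ be the differential attached to $E$.

\begin{lem}\label{congruence}
On $X_0(N)_{\BF_3}$ we have $f=\dlog\big(\prod_{q\mid m}(1-V_{q^2})U_E\big)$.
\end{lem}

\begin{proof}
The operator $V_d$ on units becomes $dV_d$ on the $\bq$-expansions of their logarithmic derivatives. By \eqref{dlogU}, the right side therefore has expansion
$$(1-V_{p_0})^2\prod_{p\mid N'}(1-V_p)^{\ord_pN'}\prod_{q\mid m}(1-V_q)(1-qV_q)\,G\pmod3.$$
The Euler polynomial of $G$ at $p$ is $(1-X)(1-pX)$. So the operators remove the Euler factor at each additive prime, and leave $1-pX\equiv1-a_p(E)X$ at each multiplicative prime. The lemma follows from the $\bq$-expansion principle.
\end{proof}

Let $Y$ be the compactified coarse moduli scheme over $\BZ_{(3)}$ of triples $(A,C,\iota)$. Here $A$ is an elliptic curve, $C$ is a cyclic subgroup of order $N_0$, and $\iota:(\BZ/m)^2\simeq A[m]$ is taken up to scalars. The scheme $Y$ is smooth and proper, and its cusps form an \'etale divisor \cite{KM}. Its geometric components are permuted transitively by $\Gal(\BQ(\mu_m)/\BQ)$. The group $\Gamma=\mathrm{PGL}_2(\BZ/m)$ acts on it.

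For $x\in\BP^1(\BZ/m)$, let $d_x:Y\to X_0(N_0)$ send $(A,C,\iota)$ to $A/\iota(x)$ with the image of $C$. For $v=\sum v_x[x]$ in $\BZ[\BP^1(\BZ/m)]=\bigotimes_{q\mid m}\BZ[\BP^1(\BF_q)]$, put
$$U^v=\prod_x(U_E\circ d_x)^{v_x}.$$
The map $v\mapsto U^v$ is $\Gamma$-equivariant. The cyclic isogeny $A/\iota(\infty)\to A\to A/\iota(0)$ of degree $m^2$, together with $C$, defines a map $j:Y\to X_0(N)$ which is generically \'etale modulo $3$. Lemma \ref{congruence} gives
\begin{equation}\label{pullback}
\dlog U^{v_0}\equiv j^*f\not\equiv0\pmod3,\qquad v_0=\bigotimes_{q\mid m}\big([\infty]-[0]\big).
\end{equation}

\medskip\noindent{\bf The Heegner point.} Choose an ideal $\fn\subset\fp_0^2$ with $\CO_1/\fn\simeq\BZ/N_0$, and put $P_n=(\BC/\CO_n,\fn^{-1}\CO_n/\CO_n)$. Let $P\in Y$ be a point above $P_c$, with $\iota$ chosen so that $d_\infty(P)=P_{cm}$. Through $\iota$, the group $(\CO_c/m)^\times/(\BZ/m)^\times$ becomes a non-split Cartan subgroup $T\subset\Gamma$. By the theory of complex multiplication, $P$ is defined over $H_{cm}$, and the action of $\Gal(H_{cm}/H)$ on $P$ identifies this Galois group with $T$. We can thus view $D_m$ in $\BZ[T]$ and put $v_1=D_m[\infty]$.

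If $\fp\mid\fn$ lies above $p\mid N'$, then $V_p$ acts on values at $P_{cm}$ as $\Fr_\fp$. Hence
\begin{equation}\label{value}
U^{v_1}(P)=D_m\,U_E(P_{cm})=\lambda D_m\varepsilon_m,\qquad
\lambda=\prod_{p\mid N'}\big(1-\omega(p)\Fr_\fp\big)^{\ord_pN'}.
\end{equation}
The ring $e_\xi R[\Gal(H_{cm}/K)]$ is local, and the image of $\lambda$ in its residue field is a product of terms $1-\omega(p)\xi(\fp)$. These are nonzero in $k$, since each $p$ is suitable and $\xi$ has order prime to $3$. So $\lambda$ is invertible on $\xi$-parts.

\begin{lem}\label{vector}
There is a $T$-invariant differential $h\in\BZ[\Gamma]\cdot j^*f$ such that
$$h\equiv\dlog U^{v_1}\not\equiv0\pmod3.$$
\end{lem}

\begin{proof}
For $q\mid m$, let $W_q$ be the degree zero part of $\BF_3[\BP^1(\BF_q)]$, modulo the line spanned by $\sum_x[x]$. This makes sense because $3\mid q+1$. Over $\overline\BF_3$, it is the sum of the $q-1$ nontrivial characters of the unipotent subgroup, which the diagonal torus permutes transitively. So $W_q$ is absolutely irreducible, and $W=\bigotimes_qW_q$ is an irreducible $\Gamma$-module.

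The group $G_q$ acts simply transitively on $\BP^1(\BF_q)$. Therefore $\sum_ic_i\sigma_q^i[\infty]$ is $G_q$-invariant modulo $\sum_x[x]$ exactly when $c_{i+1}-c_i$ is constant. Hence $W^T$ is the line spanned by $v_1$.

By \eqref{hecke}, the map $v\mapsto\dlog U^v$ modulo $3$ induces a $\Gamma$-map on $W$. It is nonzero by \eqref{pullback}, so it is injective. Its image is the reduction of the lattice $\Lambda=\BZ[\Gamma]\cdot j^*f$.

Let $\Pi_q$ be the component at $q\mid m$ of the automorphic representation of $E$. Inertia acts by two characters of order $3$, which Frobenius interchanges since $q\equiv2\pmod3$. So $\Pi_q$ is supercuspidal of depth zero. Its vectors fixed by $1+qM_2(\BZ_q)$ form a cuspidal representation of $\mathrm{PGL}_2(\BF_q)$, of dimension $q-1$. The restriction of this representation to $G_q$ is the regular representation minus two nontrivial characters, so it contains a fixed line.

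The space $\Lambda\otimes\BC$ is the tensor product of these cuspidal representations. Thus $\Lambda$ has rank $\dim W$, and $\Lambda/3\Lambda\simeq W$. Also $\Lambda^T$ is nonzero and saturated in $\Lambda$. A generator of $\Lambda^T$ reduces to a nonzero element of $W^T$, that is, to $\pm v_1$.
\end{proof}

\subsection{Descent and the Gross--Zagier Formula}

Let $J=\Pic^0(Y_\BQ)$, which we identify with its dual. Composing a parametrization $X_0(N)\to E$ with $j$ and an element of $\BZ[\Gamma]$, we get a homomorphism $J\to E$ under which the invariant differential pulls back to a nonzero multiple of $h$. Let
$$\pi:J\longrightarrow B$$
be the quotient by the identity component of its kernel. Then $B$ is isogenous to $E$ over $\BQ$, and $B^\vee\subset J$. Since $h$ is $T$-invariant, so is $\pi$.

By Lemma \ref{vector}, the residues of $\dlog U^{v_1}$ at the cusps vanish modulo $3$. So $\mathrm{div}\,U^{v_1}=3Z$ for a rational divisor $Z$, and $[Z]\in J(\BQ)[3]$. The next argument is of the kind used in \cite{Ma1}.

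\begin{prop}\label{descent}
The class $[Z]$ is a point of order $3$ on $B^\vee$. There is a Galois-equivariant homomorphism $\delta:B(H_{cm})\to H_{cm}^\times/H_{cm}^{\times3}$ such that
$$\delta(\pi(\mathcal D))=U^{v_1}(\mathcal D)$$
for every divisor $\mathcal D$ which is supported on conjugates of $P$ and has degree zero on each geometric component of $Y$.
\end{prop}

\begin{proof}
The abelian variety $J$ has good reduction at $3$, and the absolute ramification index of $\BZ_3$ is less than $3-1$. So the sequence $0\to B^\vee\to J\to J/B^\vee\to0$ extends to an exact sequence of abelian schemes over $\BZ_3$ \cite[\S7.5, Theorem 4]{BLR}.

Over $\overline\BF_3$, send a class $[Z']\in J[3]$, with $3Z'=\mathrm{div}\,g$, to $dg/g$. This map is an injective homomorphism, and its image is fixed by the Cartier operator \cite[Proposition 10]{Se}. The reduction of $[Z]$ goes to $h\bmod3$. In particular $[Z]\neq0$.

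Since $B$ is ordinary, $B^\vee(\overline\BF_3)$ has a point $t$ of order $3$. As a line bundle on each component of $Y$, it is pulled back from $B$. So its differential is nonzero and is the pullback of an invariant differential on $B$. The pullback of a N\'eron differential of $B$ is a rational multiple of $h$, and it follows that the differential of $t$ is a multiple of $h\bmod3$. Two proportional nonzero differentials fixed by the Cartier operator agree up to sign. Hence $[Z]$ reduces to $\pm t$.

The image of $[Z]$ in $(J/B^\vee)(\BZ_3)$ is now a torsion point that reduces to zero. It is therefore zero, and $[Z]\in B^\vee$.

The dual of $B^\vee\to B^\vee/\langle[Z]\rangle$ is an isogeny onto $B$ with kernel $\mu_3$. Let $\delta$ be its connecting homomorphism. Then $\delta\circ\pi$ is the descent map attached to $[Z]\in J[3]$, and with a suitable sign it is evaluation of $U^{v_1}$ on divisors \cite[Theorem 2.3]{Sc}. Here we work on each geometric component. Each contains a conjugate of $P$, so is defined over $H_{cm}$.
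\end{proof}

Let $e\geq1$ kill the classes of all cuspidal divisors in $J$. Define $\phi:Y_\BQ\to B$ by $\phi(x)=\pi(e(x-\infty_x))$, where $\infty_x$ is any cusp on the component of $x$. This map is defined over $\BQ$ and is $T$-invariant. So it factors through $Y/T$, which is the curve $X_K(N)$ of \cite{CCL}, and $\phi(P)\in B(H)$. For $\chi\in\CX$ put
$$P_\chi=\sum_{g\in\Gal(H/K)}\chi(g)^{-1}g\,\phi(P)\in B(H)\otimes\overline\BQ.$$

\begin{thm}\label{nonzero}
Assume $(*)$ and $(**)$. Then $P_\chi\neq0$ for every $\chi\in\CX$.
\end{thm}

\begin{proof}
Let $\xi$ be the prime-to-$3$ part of $\chi$. The element $g_\ell$ fixes every geometric component of $Y$, and $\xi(g_\ell)=-1$. So the divisor $e_\xi[P]$ has degree zero on each component, and we may put $y=\pi(e_\xi[P])$. This lies in $B(H)^\xi$, because $\pi$ is $T$-invariant. The composition factors of $B[3]$ are $1$ and $\omega$, so $B(H)^\xi$ is torsion free.

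Let $R'=R[\chi]$, a totally ramified extension of $R$, and put
$$y_\chi=\sum_{g\in S}\chi(g)^{-1}gy\in B(H)^\xi\otimes_RR'.$$
Then $P_\chi=e\cdot\#\Delta_H\cdot y_\chi$, so it is enough to show that $y_\chi\neq0$. For $g\in S$, the value $\chi(g)$ has $3$-power order and reduces to $1$ in $k$. By Proposition \ref{descent} and \eqref{value}, the image of $y_\chi$ under $\delta$ in $(H_{cm}^\times)^\xi\otimes_Rk$ is therefore
$$\sum_{g\in S}g\,e_\xi U^{v_1}(P)=\lambda z_m^\xi.$$
This is nonzero by Proposition \ref{primitive}, since $\lambda$ is invertible on $\xi$-parts.
\end{proof}

Every prime dividing $N$ is either split in $K$, or inert with exponent $2$, and $(N,cD)=1$. So $L(E/K,\chi,s)$ has sign $-1$. We use the following two known results.
\begin{itemize}
\item The Gross--Zagier formula \cite{YZZ,CST}, stated for $X_K(N)$ in \cite[Theorem 1.1]{CCL}: the derivative $L'(E/K,\chi,1)$ is a positive multiple of the N\'eron--Tate height of $P_\chi$.
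\item Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne}: if $B$ has no complex multiplication and $P_\chi\neq0$, then over the field cut out by $\chi$, the $\chi$-part of the Mordell--Weil group of $B$ has rank one and the $\chi$-part of $\Sha$ is finite.
\end{itemize}
Enlarging the field or applying an isogeny changes the $\chi$-part of $\Sha$ by groups of bounded exponent, so it does not affect finiteness. We obtain:

\begin{cor}\label{rankone}
Assume $(*)$ and $(**)$, and let $\chi\in\CX$. Then $L(E/K,\chi,s)$ has a simple zero at $s=1$, the character $\chi$ occurs exactly once in $E(H)\otimes\BC$, and the $\chi$-part of $\Sha(E/H)\otimes\BZ[\chi]$ is finite.
\end{cor}

\section{\bf Curves with a Point of Order Three}

\subsection{The Choice of the Curve}

We use the following consequence of Kane's asymptotic formula.

\begin{thm}[\cite{Ka}]\label{kane}
Let $L/\BQ$ be a finite Galois extension and $g_1,g_2,g_3\in\Gal(L/\BQ)$. Let $c_1,c_2,c_3$ be nonzero integers with no common factor, not all of the same sign. Suppose that $\sum c_iu_i=0$ has a solution with $u_i\in\widehat\BZ^\times=\Gal(\BQ^{\mathrm{ab}}/\BQ)$ such that $u_i=g_i$ on $L\cap\BQ^{\mathrm{ab}}$. Then for large $X$ the equation $\sum c_ip_i=0$ has $\gg X^2/(\log X)^3$ solutions in primes $p_i\leq X$ with $\Fr_{p_i}$ conjugate to $g_i$.
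\end{thm}

\begin{prop}\label{exist}
Assume that $\CX$ satisfies $(*)$, and that one of the following holds:
\begin{enumerate}
\item[(A)] $\Xi$ is a single Galois orbit;
\item[(B)] $8\nmid D$, and $\xi\varphi_\ell$ is unramified everywhere for all $\xi\in\Xi$.
\end{enumerate}
Then infinitely many curves $E/\BQ$ without complex multiplication, pairwise non-isogenous over $\overline\BQ$, satisfy $(**)$.
\end{prop}

\begin{proof}
Put $n=mp_0$. We first find an integer $a_0$ prime to $3$ and a sign $\epsilon$ such that
\begin{equation}\label{ternary}
n^2a_0^3\,p_1=27p_2+\epsilon p_3
\end{equation}
has solutions in arbitrarily large distinct suitable primes, with $p_1\equiv p_2\equiv1\pmod3$.

Let $F_0/K$ be the field cut out by the characters $\xi\varphi_\ell$. Choose a multiple $Q$ of $24D$, prime to $\ell n$, with $F_0\cap\BQ^{\mathrm{ab}}\subset\BQ(\mu_Q)$. We apply Theorem \ref{kane} to the compositum $L$ of $F_0(\mu_Q)$ and the quadratic field of conductor $\ell$. We have
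$$\Gal(L/\BQ)=\Gal(F_0(\mu_Q)/\BQ)\times\{\pm1\},$$
and $L\cap\BQ^{\mathrm{ab}}$ is generated by $\mu_Q$ and that quadratic field.

\emph{The primes dividing $Q$.} Take $a_0$ positive, even and congruent to $1$ modulo $3$. Require also that $a_0^3-27$ be a nonzero square modulo each prime $p\geq5$ dividing $Q$. This is possible by Hasse's bound for $p\geq11$, and by inspection for $p=5,7$. Put $\epsilon=\big(\frac D{a_0^3-27}\big)$. At the primes dividing $Q$, take the solution
$$u_1=n^{-2},\qquad u_2=1,\qquad u_3=\epsilon(a_0^3-27).$$
Each $u_i$ acts trivially on $K$, so it lifts to some $g_i'\in\Gal(F_0(\mu_Q)/K)$. We claim that the lifts, and signs $\epsilon_i$, can be chosen so that $g_i=(g_i',\epsilon_i)$ satisfies
\begin{equation}\label{signs}
\xi(g_i)=\epsilon_i\cdot(\xi\varphi_\ell)(g_i')\neq\omega(g_i')\qquad\text{for all }\xi\in\Xi.
\end{equation}
In case (A), this condition is the same for all $\xi$, and one of the two signs satisfies it. In case (B), we have $a_0^3-27\equiv1\pmod4$. So $\epsilon=1$, and each $u_i$ is trivial on the genus field of $K$, which contains $F_0\cap\BQ(\mu_Q)$. We can then take $g_i'$ trivial on $F_0$ and $\epsilon_i=-\omega(g_i')$.

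\emph{The prime $\ell$.} Since $\ell\geq5$, there are units $u_2,u_3\in\BZ_\ell^\times$ with Legendre symbols $\epsilon_2,\epsilon_3$ such that $27u_2+\epsilon u_3$ is a unit. The class of $a_0$ modulo $\ell$ is still free. Choose it to be a unit such that the resulting $u_1$ has Legendre symbol $\epsilon_1$.

\emph{The other primes.} These are at least $5$. Take $u_1=1$ and any unit $u_2$ for which $n^2a_0^3-27u_2$ is a unit.

Theorem \ref{kane} now applies. Only $O(X)$ of the solutions have two equal entries or contain a given prime. By \eqref{signs}, the remaining ones give the required solutions of \eqref{ternary}.

For such a solution, with the $p_i$ prime to $6cDna_0$, put
$$E:\ y^2+axy+by=x^3,\qquad a=np_1a_0,\quad b=np_1^2p_2.$$
The point $(0,0)$ has order $3$. By \eqref{ternary} we have $a^3-27b=\epsilon np_1^2p_3$. Hence
$$\Delta=b^3(a^3-27b)=\epsilon n^4p_1^8p_2^3p_3,\qquad c_4=a(a^3-24b),\qquad c_6=-a^6+36a^3b-216b^2.$$
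At a prime dividing $n$ we have $\ord\Delta=4$ and $\ord c_4\geq2$. At $p_1$ we have $\ord\Delta=8$ and $\ord c_4\geq3$. The reduction types are therefore IV and IV$^*$. In both cases inertia acts through a group of order $3$, and the conductor exponent is $2$.

At $p_2$ and $p_3$ the reduction is multiplicative. We have $-c_6\equiv a^6\pmod{p_2}$ and $-c_6\equiv-a^6/27\pmod{p_3}$. Thus $a_{p_2}(E)=1=\omega(p_2)$ and $a_{p_3}(E)=\big(\frac{-3}{p_3}\big)=\omega(p_3)$. So $(**)$ holds with $N'=p_1^2p_2p_3$.

The $j$-invariant of $E$ is non-integral exactly at $p_2$ and $p_3$. Hence $E$ has no complex multiplication, and different sets $\{p_2,p_3\}$ give curves that are not isogenous over $\overline\BQ$.
\end{proof}

\subsection{Twists with Prescribed Representations}

\begin{lem}\label{twist}
Let $\chi$ be a ring class character of $K$. There is a quadratic Dirichlet character $\varphi$ such that the set of Galois conjugates of $\chi\varphi$ satisfies $(*)$.
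\end{lem}

\begin{proof}
Write $\chi=\xi\psi$ as before. The conductor of $\chi\varphi$ is the least common multiple of those of $\xi\varphi$ and $\psi$. For a prime $p$, the group $(\CO_p\otimes\BZ_p)^\times/\BZ_p^\times$ is pro-$p$. If $p\mid D$, so is $(\CO_1\otimes\BZ_p)^\times/\BZ_p^\times$. Hence at $p\neq3$, the conductor exponent of $\psi$ is at most $1$, and it is $0$ if $p\mid D$.

If $p\nmid D$, the norm is surjective on units at $p$. So we can prescribe the component of $\varphi$ at $p$ in such a way that $\xi\varphi$ is ramified at $p$. We do this at every $p\nmid D$ where $\psi$ is ramified, and also at $p=3$ if $3\nmid D$. If $3\CO_1=\fp^2$, then $\xi$ is unramified at $\fp$ and $\xi(\fp)=\pm1$. In this case we take $\varphi$ unramified at $3$, with $\varphi(3)=-\xi(\fp)$.

These finitely many local conditions can be met, and they give (ii). Finally, multiply $\varphi$ by $\varphi_\ell$ for a large prime $\ell\equiv1\pmod{12}$. This gives (i) and preserves (ii). Both conditions pass to Galois conjugates.
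\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:one}]
Choose $\varphi$ as in Lemma \ref{twist}, and let $\CX$ be the set of conjugates of $\chi\varphi$. Take the curves $E$ given by case (A) of Proposition \ref{exist}. Corollary \ref{rankone} applies to $E$ and $\chi\varphi$, so its conclusions hold for the quadratic twist $E^\varphi$ and $\chi$. We have $L(E^\varphi,\rho,s)=L(E^\varphi/K,\chi,s)$. By Frobenius reciprocity, $\rho$ and $\chi$ have the same multiplicity in $E^\varphi(L)\otimes\BC$. So the curves $E^\varphi$ have the required properties.
\end{proof}

\begin{proof}[The Proof of Corollary \ref{cor}]
Apply Theorem \ref{th:one} to a faithful two-dimensional representation $\rho$ of $\Gal(L/\BQ)$. Let $X\subset E(L)\otimes\BQ$ be the rational isotypic component belonging to $\rho$. No nontrivial rotation fixes a nonzero vector of $X$, and each reflection fixes a subspace of half the dimension. So $X$ contains a vector with trivial stabilizer and a vector with stabilizer $\langle\tau\rangle$. Suitable multiples of these are points of infinite order which generate $L$ and $L\cap\BR$.
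\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:two}]
Take any prime $\ell\nmid6D$. Let $\CX$ be the set of all $\chi\varphi_\ell$, where $\chi$ runs over the characters of $\Gal(H_1/K)$. These characters and their prime-to-$3$ parts all have conductor $\ell$, so $(*)$ holds. Take the curves $E$ given by case (B) of Proposition \ref{exist}, and let $E'$ be the twist of $E$ by $\varphi_\ell$.

By Corollary \ref{rankone}, every $\chi$ occurs exactly once in $E'(H_1)\otimes\BC$, and every factor of
$$L(E'/H_1,s)=\prod_\chi L(E'/K,\chi,s)$$
has a simple zero at $s=1$. This proves (1). Each $\chi$-part of $\Sha(E'/H_1)\otimes\BZ[\mu_{h_K}]$ is finite, and the quotient by their sum is killed by $h_K$. So $\Sha(E'/H_1)$ has finite exponent, and it is therefore finite.
\end{proof}

\end{document}
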